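\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\M}{\mathbb{M}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\mathbin{\overline{\otimes}}}

\begin{document}
\title[Nuclearity and injectivity up to complete isomorphism]
{Nuclearity and injectivity of operator spaces up to complete isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An operator space $X$ is $\lambda$-nuclear if its identity map factors
approximately through matrix algebras with constant $\lambda$. We prove that
$X$ is $\lambda$-nuclear for some $\lambda$ if and only if $X$ is locally
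reflexive and $X^{**}$ is injective, each with some constant. Effros, Ozawa and
Ruan proved this when all the constants equal one, in which case $X^{**}$ is a
corner of a von Neumann algebra. Our proof needs no product on $X^{**}$. It
uses instead the fact that the minimal correspondence of a decomposable
idempotent is contained in its own tensor square. It follows that
$\mathcal{OL}_\infty$ spaces are locally reflexive, that the dual of a nuclear
operator space has the completely bounded approximation property, that the
quotient of a nuclear operator space by a nuclear subspace is nuclear, and that
every separable $\lambda$-injective operator space is $\lambda^2$-nuclear.
\end{abstract}
\maketitle

\section{Introduction.}\label{section: intro}
Which operator spaces can be approximated by matrix algebras? For
$C^*$-algebras the answer is given by the work of Connes, Choi--Effros and
Effros--Lance (\cite{C}, \cite{CE1}, \cite{CE2}, \cite{EL}): a $C^*$-algebra is
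nuclear exactly when its second dual is injective. Effros, Ozawa and Ruan
(\cite{EOR}) extended this to operator spaces. They proved that $X$ is
$1$-nuclear if and only if $X$ is $1$-locally reflexive and $X^{**}$ is
$1$-injective. An example of Kirchberg shows that local reflexivity cannot be
omitted (see \cite{EOR}).

The Banach space model for these results is isomorphic: by
Lindenstrauss--Rosenthal (\cite{LR}), a Banach space is an
$\mathcal{L}_\infty$ space exactly when its second dual is injective with some
constant. Constants greater than one are also unavoidable in the theory of
$\mathcal{OL}_\infty$ spaces (\cite{ER1}, \cite{JOR}, \cite{JNRX}) and in that
of separable extension properties (\cite{R}, \cite{OR}). This raises the
problem of whether the Effros--Ozawa--Ruan theorem holds with arbitrary
constants. For $C^*$-algebras the problem reduces to the classical case,
because Christensen--Sinclair (\cite{CS}) and Pisier (\cite{Pi}) showed that a
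$\lambda$-injective von Neumann algebra is injective, and Pisier showed that a
$\lambda$-nuclear $C^*$-algebra is nuclear. The first of these reductions is
also used for noncommutative $L_1$-spaces in the recent paper \cite{HX}. No
such reduction is available for a general operator space. The method of
\cite{EOR} does not apply either, since it depends on a $1$-injective dual
operator space being a corner of an injective von Neumann algebra. To our
knowledge, both implications have remained open. In this paper we prove both
(Theorem~\ref{main}).

Section~\ref{section: idempotents} is about normal idempotents on a von Neumann
algebra. We give two conditions, each of which forces such an idempotent to
factor through an injective von Neumann algebra by normal maps. The difficulty
is that the completely positive maps which dominate an idempotent $Q$ need not
have bounded powers, so they cannot be averaged. However, the equation $Q=Q^2$
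gives an \emph{isometric} embedding of the minimal correspondence of $Q$ into
its tensor square, whatever the norm of $Q$ may be. This embedding produces a
$*$-endomorphism, which can be averaged.

Section~\ref{section: main} contains the main result and its corollaries. The
two directions of the result come from the two conditions of
Section~\ref{section: idempotents}. One concerns the left action on the
correspondence, and the other the right action.

Of Section~\ref{section: idempotents}, only the statement of
Theorem~\ref{factorization} is needed to read Section~\ref{section: main}.

\section{Preliminaries.}\label{section: pre}
Our general references are \cite{ER}, \cite{P} and \cite{BO}. Operator spaces
are complete, representations are unital $*$-representations, and $\odot$ is
the algebraic tensor product.

For an operator space $X$ and $\lambda\ge1$, let $\F_\lambda(X)$ be the set of
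all maps $vu$, where $u: X\to\M_n$ and $v:\M_n\to X$ for some $n$, and
$\|u\|_{cb}\le1$, $\|v\|_{cb}\le\lambda$. Block diagonal sums show that
$\F_\lambda(X)$ is convex.

\begin{definition}\label{notions}
Let $X\subset\B(H)$ be an operator space, and let $\lambda\ge1$.
\begin{itemize}
\item[(1)] $X$ is {\bf $\lambda$-nuclear} if $\id_X$ is in the point-norm
closure of $\F_\lambda(X)$.
\item[(2)] $X$ is {\bf $\lambda$-injective} if there is a projection from
$\B(H)$ onto $X$ of cb-norm at most $\lambda$.
\item[(3)] $X$ has the {\bf $\lambda$-WEP} (weak expectation property) if the
inclusion $X\to X^{**}$ extends to a map $\B(H)\to X^{**}$ of cb-norm at most
$\lambda$.
\item[(4)] $X$ is {\bf $\lambda$-locally reflexive} if every complete
contraction from a finite-dimensional operator space $G$ into $X^{**}$ is a
point-weak* limit of maps $G\to X$ of cb-norm at most $\lambda$.
\end{itemize}
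\end{definition}
By the Arveson--Wittstock extension theorem, (2) and (3) do not depend on the
embedding of $X$. \emph{When the constant is omitted, we mean that the property
holds for some $\lambda$.} The one exception is the phrase ``injective von
Neumann algebra'', which has its usual meaning ($\lambda=1$).

We use two classical facts about an injective von Neumann algebra $N$. First,
its commutant in any normal representation is injective. Second, $N$ is
semidiscrete: $\id_N$ is a point-weak* limit of maps $\psi\varphi$, where
$\varphi: N\to\M_n$ and $\psi:\M_n\to N$ are completely positive contractions
and $\varphi$ is normal. See \cite{C}, \cite{EL}, and \cite{BO} Sections 3.8
and 9.3.

\vspace{5mm}
Next we recall correspondences (\cite{T} Chapter IX, \S3). Let $M$ be a von
Neumann algebra. A {\bf right $M$-module} is a Hilbert space $\Hi$ with a
normal representation $\rho$ of $M^{\op}$, and we put
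$\Le(\Hi):=\rho(M^{\op})'$. For the standard form we have $\Le(L^2(M))=M$. A
{\bf correspondence} over $M$ is a right $M$-module $\Hi$ with a normal
representation $\pi: M\to\Le(\Hi)$. We write $\Hi\subset\K$ if there is an
isometric bimodule map from $\Hi$ into $\K$.

The relative tensor product $\otimes_M$ is associative, has $L^2(M)$ as a unit,
and is functorial for bounded module maps. It can be described as follows.
Every right $M$-module has the form $\K=p(\ell_2(I)\otimes L^2(M))$ for a
projection $p\in\B(\ell_2(I))\wt M$. Then $\Le(\K)=p(\B(\ell_2(I))\wt M)p$, and
for $T\in\Le(\K)$,
\begin{equation}\label{fusion}
\K\otimes_M\Hi=(\id\otimes\pi)(p)\,(\ell_2(I)\otimes\Hi),\qquad
T\otimes1=(\id\otimes\pi)(T).
\end{equation}

\vspace{5mm}
A linear map $u: A\to B$ between unital $C^*$-algebras is {\bf
$c$-decomposable} if there are maps $S_1, S_2: A\to B$ of norm at most $c$ such
that
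$$S: A\to\M_2(B);\quad
S(a):=\left[\begin{matrix}S_1(a)&u(a)\\u(a^*)^*&S_2(a)\end{matrix}\right]$$
is completely positive (\cite{H}). The next lemma collects known facts.

\begin{lemma}\label{dec}
Let $A$ be a unital $C^*$-algebra, and let $M$ be a von Neumann algebra.
\begin{enumerate}
\item Every map $u: A\to\B(H)$ with $\|u\|_{cb}\le c$ has the form
$u(a)=V^*\sigma(a)W$, where $\sigma$ is a representation of $A$ and
$\|V\|, \|W\|\le\sqrt c$. In particular, $u$ is $c$-decomposable.
\item The composition of a $c$-decomposable map and a $c'$-decomposable map is
$cc'$-decomposable. A point-weak* limit of $c$-decomposable maps $A\to M$ is
$c$-decomposable, and so is its normal extension $A^{**}\to M$.
\item A map $u: A\to M$ is $c$-decomposable if and only if
$u(a)=V^*\sigma(a)W$ for a right $M$-module $\Hi$, a representation
$\sigma: A\to\Le(\Hi)$, and right module maps $V, W: L^2(M)\to\Hi$ of norm at
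most $\sqrt c$.
\item Every $c$-decomposable map $v:\M_n\to A^{**}$ is a point-weak* limit of
maps $\M_n\to A$ of cb-norm at most $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is the representation theorem of Wittstock, Haagerup and Paulsen (\cite{P}
Chapter 8). For compositions, see \cite{H} Section 1. The rest of (2) follows
by taking a point-weak* cluster point of the maps $S$, and then its normal
extension.

For (3), let $\Hi$ be the Stinespring space of $S$, that is, the Hausdorff
completion of $A\odot(L^2(M)\oplus L^2(M))$ for the form
$\langle a\otimes\xi, b\otimes\eta\rangle=\langle S(b^*a)\xi, \eta\rangle$. The
algebra $A$ acts on the first factor. The diagonal right action of $M$ commutes
with $\M_2(M)$, so it induces a normal right action on $\Hi$. Put
$V\zeta:=1\otimes(\zeta, 0)$ and $W\zeta:=1\otimes(0, \zeta)$. For the
converse, take $S_1=V^*\sigma(\cdot)V$ and $S_2=W^*\sigma(\cdot)W$.

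For (4), take the square root of the positive matrix
$[S(e_{ij})]\in\M_{2n}(A^{**})$. Its entries form two columns
$a, b\in\M_{2n^2, 1}(A^{**})$ such that $v(x)=a^*(x\otimes1_{2n})b$,
$a^*a=S_1(1)$ and $b^*b=S_2(1)$. By Kaplansky's density theorem, $a$ and $b$
are strong limits of columns over $A$ of norm at most $\sqrt c$.
\end{proof}

Let $\mathcal{A}$ be a unital $*$-algebra, and let
$\Phi:\mathcal{A}\to\B(L)$ be linear. A {\bf dilation} of $\Phi$ is a triple
$(\Pi, V, W)$, where $\Pi$ is a representation of $\mathcal{A}$ by bounded
operators on a Hilbert space $H$, and $V, W: L\to H$ are bounded operators with
$\Phi=V^*\Pi(\cdot)W$. It is {\bf minimal} if each of the sets
$\Pi(\mathcal{A})VL$ and $\Pi(\mathcal{A})WL$ is total in $H$. The following
uniqueness argument goes back to Paulsen--Suen (\cite{PS}).

\begin{lemma}\label{minimal}
Let $(\Pi, V, W)$ be a dilation of $\Phi$ on $H$.
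\begin{enumerate}
\item There is a projection $e\in\Pi(\mathcal{A})'$ such that
$(\Pi(\cdot)|_{eH}, eV, eW)$ is a minimal dilation of $\Phi$.
\item If $(\Pi, V, W)$ is minimal and $(\Pi', V', W')$ is any dilation of
$\Phi$, then $\Pi$ is unitarily equivalent to a subrepresentation of $\Pi'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $f$ be the projection onto the closed span of $\Pi(\mathcal{A})WL$, and
let $e\le f$ be the projection onto the closed span of $\Pi(\mathcal{A})fVL$.
Both commute with $\Pi(\mathcal{A})$, and $eV=fV$. Hence
$\Phi=(fV)^*\Pi(\cdot)W=(eV)^*\Pi(\cdot)eW$. The set $\Pi(\mathcal{A})eVL$ is
total in $eH$ by definition, and $\Pi(\mathcal{A})eWL=e\Pi(\mathcal{A})WL$ is
total in $efH=eH$.

(2) By (1), we may assume that both dilations are minimal. Put
$$T\Big(\sum_i\Pi(a_i)W\zeta_i\Big):=\sum_i\Pi'(a_i)W'\zeta_i.$$
If $\xi$ is the vector in parentheses, $b\in\mathcal{A}$ and $\eta\in L$, then
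$$\langle T\xi, \Pi'(b)V'\eta\rangle
=\sum_i\langle\Phi(b^*a_i)\zeta_i, \eta\rangle
=\langle\xi, \Pi(b)V\eta\rangle.$$
By minimality, this identity shows that $T$ is well defined and closable, and
that its closure $\overline T$ is one-to-one. The domain and the range of
$\overline T$ are dense. Its graph is invariant under the $*$-representation
$\Pi\oplus\Pi'$, and therefore reduces it. So the unitary in the polar
decomposition of $\overline T$ intertwines $\Pi$ and $\Pi'$.
\end{proof}
The unitary in (2) need not carry $V$ to $V'$ or $W$ to $W'$. We shall only use
the equivalence of the representations.

\section{Normal idempotents and injective von Neumann algebras}
\label{section: idempotents}
In this section we prove the factorization theorem on which the main result
rests. The conditions in the next definition are relatives of the injectivity
and amenability conditions for correspondences studied in \cite{AD} and
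\cite{BMO}.

\begin{definition}
Let $\Hi$ be a correspondence over $M$, with actions $\pi$ and $\rho$.
\begin{itemize}
\item[(1)] $\Hi$ is {\bf left extendable} if, for some faithful normal
representation $M\subset\B(L)$, the map $\pi$ extends to a complete contraction
$\B(L)\to\rho(M^{\op})'$.
\item[(2)] $\Hi$ is {\bf right extendable} if, for some faithful normal
representation $M^{\op}\subset\B(L)$, the map $\rho$ extends to a complete
contraction $\B(L)\to\pi(M)'$.
\item[(3)] $\Hi$ is {\bf injectively split} if there is an injective von
Neumann algebra $N$ with $\pi(M)\subset N\subset\rho(M^{\op})'$.
\end{itemize}
\end{definition}
The extensions in (1) and (2) are not required to be normal. In the following
lemma, the algebra $N$ is a noncommutative Poisson boundary, realized as the
fixed point algebra of an endomorphism in the manner of Arveson (see \cite{I}).

\begin{lemma}\label{split}
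Let $\Hi$ be a correspondence over $M$ such that $\Hi\subset\Hi\otimes_M\Hi$.
If $\Hi$ is left extendable or right extendable, then $\Hi\subset\K$ for some
injectively split correspondence $\K$.
\end{lemma}
\begin{proof}
First assume that $\Hi$ is left extendable, and let $\psi:\B(L)\to\Le(\Hi)$ be
a complete contraction extending $\pi$. Let $w:\Hi\to\Hi\otimes_M\Hi$ be an
isometric bimodule map. Write $\Hi^n$ for the $n$-th relative tensor power of
$\Hi$, and apply $w$ to the first factor to obtain isometric bimodule maps
$$w_n:=w\otimes1\otimes\cdots\otimes1:\Hi^n\to\Hi^{n+1},\qquad n\ge1.$$
Let $\K$ be the Hilbert space inductive limit of this sequence. It is a
correspondence, and $\Hi\subset\K$. The correspondence $\K\otimes_M\Hi$ is the
inductive limit of the spaces $\Hi^n\otimes_M\Hi=\Hi^{n+1}$ under the maps
$w_n\otimes1=w_{n+1}$. This is the same sequence with its first term removed.
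Hence there is a unitary bimodule map $U:\K\otimes_M\Hi\to\K$. Define
$$\theta:\Le(\K)\to\Le(\K);\quad\theta(T):=U(T\otimes1)U^*.$$
This is a normal unital $*$-endomorphism. Its fixed point set $N$ is a von
Neumann subalgebra of $\Le(\K)$. Since $U$ is a left module map, $N$ contains
the left action of $M$ on $\K$. It remains to show that $N$ is injective.

Let $E$ be a point-weak* cluster point of the maps
$\frac1m\sum_{k=1}^m\theta^k$. Since $\theta$ is normal, $\theta E=E$. So $E$
is a completely contractive projection from $\Le(\K)$ onto $N$.

Now describe the right module $\K$ as in \eqref{fusion}, so that
$$\Le(\K)=p(\B(\ell_2(I))\wt M)p\subset\B(\ell_2(I)\otimes L).$$
Regard the elements of $\B(\ell_2(I)\otimes L)$ as $I\times I$ matrices over
$\B(L)$. The norm of a matrix is the supremum of the norms of its finite
submatrices. Hence applying $\psi$ to each entry defines a complete contraction
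$$\psi_I:\B(\ell_2(I)\otimes L)\to\B(\ell_2(I))\wt\Le(\Hi),$$
which agrees with $\id\otimes\pi$ on $\B(\ell_2(I))\wt M$. Put
$\tilde p:=(\id\otimes\pi)(p)$. The operator $\tilde p\,\psi_I(T)\tilde p$ acts
on $\K\otimes_M\Hi$ and commutes with the right action. By \eqref{fusion},
$$\tilde\theta:\B(\ell_2(I)\otimes L)\to\Le(\K);\quad
\tilde\theta(T):=U\tilde p\,\psi_I(T)\tilde p\,U^*$$
is a complete contraction extending $\theta$. Thus $E\tilde\theta$ is a
completely contractive projection from $\B(\ell_2(I)\otimes L)$ onto $N$, and
$N$ is injective.

If $\Hi$ is right extendable, exchange the two actions and regard $\Hi$ as a
correspondence over $M^{\op}$. This operation reverses the order of relative
tensor products, so the hypothesis $\Hi\subset\Hi\otimes_M\Hi$ is preserved.
The first case gives a correspondence $\K\supset\Hi$ and an injective von
Neumann algebra $N_1$ on $\K$ with $\rho(M^{\op})\subset N_1\subset\pi(M)'$.
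Then $N:=N_1'$ is injective, and $\pi(M)\subset N\subset\rho(M^{\op})'$.
\end{proof}

\begin{theorem}\label{factorization}
Let $M$ be a von Neumann algebra, and let $Q: M\to M$ be a normal linear map
with $Q^2=Q$. Assume one of the following:
\begin{itemize}
\item[(I)] for some faithful normal representation $M\subset\B(L)$, the map $Q$
extends to a $c$-decomposable map $\B(L)\to M$;
\item[(II)] $M=A^{**}$ for a unital $C^*$-algebra $A$, and $Q|_A$ is a
point-weak* limit of maps $vu$, where $u: A\to\M_n$ is completely contractive
and $v:\M_n\to M$ is $c$-decomposable.
\end{itemize}
Then there are an injective von Neumann algebra $N$, a normal $*$-homomorphism
$\alpha: M\to N$, and a normal $c$-decomposable map $\beta: N\to M$ such that
$Q=\beta\alpha$.
\end{theorem}
\begin{proof}
We may assume that $Q\ne0$. Let $\rho_0$ be the right action on $L^2(M)$, and
define
$$\Phi: M\odot M^{\op}\to\B(L^2(M));\quad\Phi(a\otimes y):=Q(a)\rho_0(y).$$

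\emph{The minimal correspondence.} In both cases $Q$ is $c$-decomposable; in
case (II) this follows from Lemma~\ref{dec}~(1) and (2). So Lemma~\ref{dec}~(3)
gives a dilation of $\Phi$, and we cut it down to a minimal one by
Lemma~\ref{minimal}~(1). The projection used there commutes with both actions.
We therefore obtain a right $M$-module $\Hi$, a representation
$\pi: M\to\Le(\Hi)$, and right module maps $V, W: L^2(M)\to\Hi$ of norm at most
$\sqrt c$ such that
$$Q(a)=V^*\pi(a)W,\qquad a\in M.$$
Since $V$ and $W$ are right module maps, minimality says that each of
$\pi(M)VL^2(M)$ and $\pi(M)WL^2(M)$ is total in $\Hi$. The functionals
$$a\mapsto\langle\pi(a)\pi(b)W\zeta, \pi(b')V\zeta'\rangle
=\langle Q(b'^*ab)\zeta, \zeta'\rangle$$
are normal. Every coefficient of $\pi$ is a norm limit of linear combinations
of these, so $\pi$ is normal. Thus $\Hi$ is a correspondence. Let $\Pi$ denote
the representation $a\otimes y\mapsto\pi(a)\rho(y)$ of $M\odot M^{\op}$ on
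$\Hi$.

\emph{The tensor square.} Identify $\Hi$ with $L^2(M)\otimes_M\Hi$, and define
right module maps from $L^2(M)$ to $\Hi\otimes_M\Hi$ by
$V_2:=(V\otimes1)V$ and $W_2:=(W\otimes1)W$. For $a\in M$,
$$(V\otimes1)^*(\pi(a)\otimes1)(W\otimes1)=Q(a)\otimes1=\pi(Q(a)),$$
and therefore
$$V_2^*(\pi(a)\otimes1)W_2=V^*\pi(Q(a))W=Q(Q(a))=Q(a).$$
So $\Hi\otimes_M\Hi$ carries a second dilation of $\Phi$. By
Lemma~\ref{minimal}~(2),
$$\Hi\subset\Hi\otimes_M\Hi.$$

\emph{In case (I), $\Hi$ is left extendable.} Apply Lemma~\ref{dec}~(3) to the
extension of $Q$. We get a right $M$-module $\Hi_1$ and a representation
$\sigma:\B(L)\to\Le(\Hi_1)$ such that $\sigma|_M$ and the right action give a
dilation of $\Phi$. By Lemma~\ref{minimal}~(2), there is an isometric right
module map $J:\Hi\to\Hi_1$ with $J\pi(a)=\sigma(a)J$ for all $a\in M$. Then
$J^*\sigma(\cdot)J:\B(L)\to\Le(\Hi)$ is a complete contraction extending $\pi$.

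\emph{In case (II), $\Hi$ is right extendable.} Let $u$ and $v$ be as in (II).
Since $\M_n\odot M^{\op}$ has only one $C^*$-norm, Lemma~\ref{dec}~(3) shows
that the map $x\otimes y\mapsto v(x)\rho_0(y)$ has cb-norm at most $c$ on
$\M_n\otimes_{\min}M^{\op}$. Hence $a\otimes y\mapsto vu(a)\rho_0(y)$ has
cb-norm at most $c$ on $A\otimes_{\min}M^{\op}$. Passing to the limit in the
weak operator topology, we see that $\Phi|_{A\odot M^{\op}}$ is completely
bounded for the minimal tensor norm. By Lemma~\ref{dec}~(1), it has a dilation
whose representation is continuous for that norm.

On the other hand, $(\Pi|_{A\odot M^{\op}}, V, W)$ is a minimal dilation of
$\Phi|_{A\odot M^{\op}}$, because $\pi$ is normal and $A$ is weak* dense in
$M$. By Lemma~\ref{minimal}~(2), $\Pi|_{A\odot M^{\op}}$ extends to a
representation of $A\otimes_{\min}M^{\op}$.

We now use Lance's argument (\cite{L}). Take a faithful normal representation
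$M^{\op}\subset\B(L)$. By Arveson's theorem, our representation of
$A\otimes_{\min}M^{\op}$ extends to a unital completely positive map
$\Psi: A\otimes_{\min}\B(L)\to\B(\Hi)$. The algebra $A\otimes1$ lies in the
multiplicative domain of $\Psi$. So $b\mapsto\Psi(1\otimes b)$ takes values in
$\pi(A)'=\pi(M)'$, and it extends $\rho$.

\emph{The factorization.} In either case, Lemma~\ref{split} gives a
correspondence $\K\supset\Hi$ and an injective von Neumann algebra
$N\subset\Le(\K)$ containing the left action. Let $\alpha: M\to N$ be that
action. Regard $V$ and $W$ as maps into $\K$, and put $\beta(T):=V^*TW$ for
$T\in N$. The operator $\beta(T)$ commutes with $\rho_0(M^{\op})$, so it lies
in $M$. The map $\beta$ is normal, it is $c$-decomposable by
Lemma~\ref{dec}~(3), and $\beta\alpha=Q$.
\end{proof}

\section{Nuclearity and injectivity of an operator space}\label{section: main}
We are now ready for the main theorem. Recall that each property in its
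statement is meant with an arbitrary constant. Taking $\lambda=\mu=1$ in the
estimates recovers the theorem of \cite{EOR} quoted in
Section~\ref{section: intro}.

\begin{theorem}\label{main}
For an operator space $X$, the following are equivalent:
\begin{itemize}
\item[(i)] $X$ is nuclear;
\item[(ii)] $X$ is locally reflexive and has the WEP;
\item[(iii)] $X$ is locally reflexive and $X^{**}$ is injective;
\item[(iv)] $X$ is locally reflexive, and $X^*$ is completely isomorphic to a
completely complemented subspace of the predual of an injective von Neumann
algebra;
\item[(v)] for some $\nu$, there is a net $(T_i)$ in $\F_\nu(X)$ such that
$T_i^{**}\to\id_{X^{**}}$ in the point-weak* topology.
\end{itemize}
More precisely, if $X$ is $\lambda$-nuclear, then $X$ is $\lambda^2$-locally
reflexive, $X^{**}$ is $\lambda^2$-injective, and {\rm(v)} holds with
$\nu=\lambda^2$. If $X$ is $\mu$-locally reflexive and has the $\lambda$-WEP
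(in particular, if $X$ is $\mu$-locally reflexive and $X^{**}$ is
$\lambda$-injective), then $X$ is $(\lambda\mu)^2$-nuclear.
\end{theorem}
\begin{proof}
$\underline{\text{(iv)}\implies\text{(iii)}\implies\text{(ii)}:}$ Under (iv),
$X^{**}$ is completely isomorphic to a completely complemented subspace of an
injective von Neumann algebra, so it is injective. If $X^{**}$ is
$\lambda$-injective, then $X$ has the $\lambda$-WEP by the Arveson--Wittstock
extension theorem.

$\underline{\text{(v)}\implies\text{(i)}:}$ The maps $T_i$ converge to $\id_X$
in the point-weak topology. Since $\F_\nu(X)$ is convex, $X$ is $\nu$-nuclear.
Note also that each $T_i^{**}$ takes values in $X$ and has cb-norm at most
$\nu$. So (v) implies that $X$ is $\nu$-locally reflexive.

It remains to prove the following implication, which is the main one.

$\underline{\text{(i) or (ii)}\implies\text{(iv) and (v)}:}$ Let
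$X\subset A:=\B(H)$ and $M:=A^{**}$, and identify $X^{**}$ with the weak*
closure of $X$ in $M$. If $X$ is $\lambda$-nuclear, put $c:=\lambda$. If
instead $X$ is $\mu$-locally reflexive with the $\lambda$-WEP, put
$c:=\lambda\mu$. We claim that there is a normal projection $Q$ from $M$ onto
$X^{**}$ with $\|Q\|_{cb}\le\lambda$ which satisfies (I) or (II) of
Theorem~\ref{factorization}, and which has the following property:
\begin{itemize}
\item[($*$)] for every finite-dimensional subspace $G\subset A$, the map $Q|_G$
is a point-weak* limit of maps $G\to X$ of cb-norm at most $c$.
\end{itemize}

Suppose that $X$ is $\lambda$-nuclear, and let $(v_iu_i)$ be a net in
$\F_\lambda(X)$ converging pointwise to $\id_X$. Extend each $u_i$ to a
complete contraction $\tilde u_i: A\to\M_{n_i}$. After passing to a subnet, the
maps $v_i\tilde u_i: A\to X$ converge in the point-weak* topology to a map
$q: A\to X^{**}$. We have $\|q\|_{cb}\le\lambda$ and $q|_X=\id_X$. Hence the
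normal extension $Q: M\to X^{**}$ of $q$ is a projection onto $X^{**}$, and
($*$) holds. Each $v_i$ is $\lambda$-decomposable as a map into $A=\B(H)$ by
Lemma~\ref{dec}~(1), and so also as a map into $M$. Thus $Q$ satisfies (II).

Suppose instead that $X$ is $\mu$-locally reflexive with the $\lambda$-WEP. Let
$q: A\to X^{**}$ extend the inclusion of $X$ with $\|q\|_{cb}\le\lambda$, and
let $Q$ be its normal extension. Again $Q$ is a projection onto $X^{**}$. For
every finite-dimensional subspace $G\subset M$, local reflexivity shows that
$Q|_G$ is a point-weak* limit of maps $r: G\to X$ with $\|r\|_{cb}\le c$. This
includes ($*$). Take a faithful normal representation $M\subset\B(L)$. Each $r$
extends to a map $\tilde r:\B(L)\to A=\B(H)$ of cb-norm at most $c$, and
$\tilde r$ is $c$-decomposable by Lemma~\ref{dec}~(1). As $G$ increases and the
approximation improves, we obtain a bounded net of maps $\tilde r:\B(L)\to M$
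which converges to $Q$ on $M$ in the point-weak* topology. Any point-weak*
cluster point of this net extends $Q$, and is $c$-decomposable by
Lemma~\ref{dec}~(2). Thus $Q$ satisfies (I), and the claim is proved.

Let $N$, $\alpha$ and $\beta$ be given by Theorem~\ref{factorization}. Since
$Q\beta\alpha=Q$, the composition
\begin{equation}\label{retract}
X^{**}\overset{\alpha}{\longrightarrow}N
\overset{Q\beta}{\longrightarrow}X^{**}
\end{equation}
is the identity. Both maps are weak* continuous, and their cb-norms are at most
$1$ and $\lambda c$, respectively. Hence $X^{**}$ is $\lambda c$-injective.
Taking preadjoints, we see that $X^*$ is completely isomorphic to a completely
complemented subspace of $N_*$.

Now we prove (v) with $\nu=c^2$. Let $\mathcal{C}$ be the point-weak* closure
of $\{T^{**};\;T\in\F_{c^2}(X)\}$ among the linear maps on $X^{**}$. Let
$\varphi: N\to\M_n$ and $\psi:\M_n\to N$ be completely positive contractions,
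with $\varphi$ normal. The map $\varphi\alpha|_{X^{**}}$ is a weak* continuous
complete contraction, so it equals $u^{**}$ for a complete contraction
$u: X\to\M_n$.

If $v:\M_n\to A$ has cb-norm at most $c$, then ($*$), applied to $G=v(\M_n)$,
shows that $Qv$ is a point-weak* limit of maps $\M_n\to X$ of cb-norm at most
$c^2$. Hence $Qvu^{**}\in\mathcal{C}$. The map $\beta\psi:\M_n\to A^{**}$ is
$c$-decomposable, so by Lemma~\ref{dec}~(4) it is a point-weak* limit of such
maps $v$. Since $Q$ is normal, it follows that
$$Q\beta\,\psi\varphi\,\alpha|_{X^{**}}=Q\beta\psi u^{**}\in\mathcal{C}.$$
Finally, $N$ is semidiscrete, so we may let $\psi\varphi$ tend to $\id_N$ in
the point-weak* topology. Since $Q\beta$ is normal, \eqref{retract} gives
$\id_{X^{**}}\in\mathcal{C}$.

This proves (v). As noted above, it follows that $X$ is $c^2$-nuclear and
$c^2$-locally reflexive. This completes the proof of (iv) and of the estimates.
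\end{proof}

Recall that $X$ is an $\mathcal{OL}_{\infty, \lambda}$ space if it is the
closure of a directed union of finite-dimensional subspaces, each at completely
bounded distance at most $\lambda$ from a finite-dimensional $C^*$-algebra
(\cite{ER1}). Such a space is $\lambda$-nuclear by the Arveson--Wittstock
extension theorem. So the next corollary is an operator space counterpart of
the duality between $\mathcal{L}_\infty$ and $\mathcal{L}_1$ spaces in
\cite{LR}.

\begin{corollary}\label{dual}
Let $X$ be $\lambda$-nuclear, for instance an $\mathcal{OL}_{\infty, \lambda}$
space. Then every closed subspace of $X$ is $\lambda^2$-locally reflexive, and
$X^*$ has the completely bounded approximation property with constant
$\lambda^2$.
\end{corollary}
\begin{proof}
By Goldstine's theorem, $X$ is $\mu$-locally reflexive if and only if the
identity map $G^*\otimes_{\min}X^{**}\to(G^*\otimes_{\min}X)^{**}$ has norm at
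most $\mu$ for every finite-dimensional $G$. Both sides respect subspaces of
$X$ isometrically. So the first statement follows from Theorem~\ref{main}.

For the net in Theorem~\ref{main}~(v), we have $T_i^*\to\id_{X^*}$ in the
point-weak topology. Suitable convex combinations converge in the point-norm
topology. They have finite rank and cb-norm at most $\lambda^2$.
\end{proof}

The following extends the fact that ideals and quotients of nuclear
$C^*$-algebras are nuclear.

\begin{corollary}\label{quotient}
Let $Y$ be a closed subspace of a nuclear operator space $X$. Then $Y$ is
nuclear if and only if $Y^{\perp\perp}$ is completely complemented in $X^{**}$.
In this case, $X/Y$ is nuclear.
\end{corollary}
\begin{proof}
If $Y$ is nuclear, then $Y^{\perp\perp}=Y^{**}$ is injective by
Theorem~\ref{main}, so it is completely complemented in $X^{**}$.

Conversely, suppose that $Y^{\perp\perp}$ is completely complemented in
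$X^{**}$. Since $X^{**}$ is injective, so are $Y^{**}$ and
$(X/Y)^{**}=X^{**}/Y^{\perp\perp}$. The space $Y$ is locally reflexive by
Corollary~\ref{dual}. Let $\kappa: X\to X/Y$ be the quotient map, and let $s$
be a completely bounded right inverse of $\kappa^{**}$. Given a complete
contraction $u$ from a finite-dimensional space $G$ into $(X/Y)^{**}$, use the
local reflexivity of $X$ to approximate $su$ by maps $r: G\to X$. Then the maps
$\kappa r$ approximate $u$ in the point-weak* topology, with a bound on their
cb-norms that is independent of $G$ and $u$. So $X/Y$ is locally reflexive too,
and Theorem~\ref{main} applies to both $Y$ and $X/Y$.
\end{proof}

Our last application concerns the extension properties studied in \cite{R} and
\cite{OR}. An operator space $X$ has the $\lambda$-CSEP (complete separable
extension property) if, whenever $Y\subset Z$ are separable operator spaces,
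every complete contraction $Y\to X$ has an extension $Z\to X$ of cb-norm at
most $\lambda$.

\begin{corollary}\label{separable}
Let $X$ be an operator space.
\begin{enumerate}
\item If $X$ is reflexive, then $X$ is injective if and only if it is nuclear.
\item If $X$ is separable and $\lambda$-injective, then $X$ is
$\lambda^2$-nuclear. In particular, $X$ is exact and has the completely bounded
approximation property.
\item If $X$ is separable, $\mu$-locally reflexive, and has the $\lambda$-CSEP,
then $X$ is $(\lambda\mu)^2$-nuclear.
\end{enumerate}
\end{corollary}
\begin{proof}
A reflexive operator space is $1$-locally reflexive, so (1) is a special case
of Theorem~\ref{main}. Rosenthal proved that every separable injective operator
space is reflexive (\cite{R} Section 2), and this gives (2).

For (3), let $X\subset\B(H)$. For each finite-dimensional $G\subset\B(H)$,
there is a projection from $X+G$ onto $X$ of cb-norm at most $\lambda$. A
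point-weak* limit of these projections along a cofinal ultrafilter is a map
$\B(H)\to X^{**}$ of cb-norm at most $\lambda$ which fixes $X$. So $X$ has the
$\lambda$-WEP, and Theorem~\ref{main} applies.
\end{proof}

Rosenthal asked in \cite{R} whether every separable infinite-dimensional
injective operator space is completely isomorphic to $R$, $C$ or $R\oplus C$,
where $R$ and $C$ are the row and column Hilbert spaces. We do not settle this
question. Pisier and Shlyakhtenko proved that an operator space and its dual
are both exact if and only if the space is completely isomorphic to the direct
sum of a row and a column Hilbert space (\cite{PSh}). By
Corollary~\ref{separable}~(2), Rosenthal's question is therefore equivalent to
asking whether the dual of a separable injective operator space is exact.

\begin{thebibliography}{99}
\bibitem{AD} C. Anantharaman-Delaroche, {\em Amenable correspondences and
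approximation properties for von Neumann algebras}, Pacific Journal of
Mathematics {\bf 171} (1995), 309--341.
\bibitem{BMO} J. Bannon, A. Marrakchi and N. Ozawa, {\em Full factors and
co-amenable inclusions}, Communications in Mathematical Physics {\bf 378}
(2020), 1107--1121.
\bibitem{BO} N. P. Brown and N. Ozawa, {\em $C^*$-Algebras and
Finite-Dimensional Approximations}, American Mathematical Society, 2008.
\bibitem{CE1} M.-D. Choi and E. G. Effros, {\em Nuclear $C^*$-algebras and
injectivity: the general case}, Indiana University Mathematics Journal {\bf 26}
(1977), 443--446.
\bibitem{CE2} M.-D. Choi and E. G. Effros, {\em Nuclear $C^*$-algebras and the
approximation property}, American Journal of Mathematics {\bf 100} (1978),
61--79.
\bibitem{CS} E. Christensen and A. M. Sinclair, {\em On von Neumann algebras
which are complemented subspaces of $B(H)$}, Journal of Functional Analysis
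{\bf 122} (1994), 91--102.
\bibitem{C} A. Connes, {\em Classification of injective factors}, Annals of
Mathematics {\bf 104} (1976), 73--115.
\bibitem{EL} E. G. Effros and E. C. Lance, {\em Tensor products of operator
algebras}, Advances in Mathematics {\bf 25} (1977), 1--34.
\bibitem{EOR} E. G. Effros, N. Ozawa and Z.-J. Ruan, {\em On injectivity and
nuclearity for operator spaces}, Duke Mathematical Journal {\bf 110} (2001),
489--521.
\bibitem{ER1} E. G. Effros and Z.-J. Ruan, {\em $\mathcal{OL}_p$ spaces},
Contemporary Mathematics {\bf 228} (1998), 51--77.
\bibitem{ER} E. G. Effros and Z.-J. Ruan, {\em Operator Spaces}, Oxford
University Press, 2000.
\bibitem{H} U. Haagerup, {\em Injectivity and decomposition of completely
bounded maps}, Lecture Notes in Mathematics {\bf 1132}, Springer, 1985,
170--222.
\bibitem{HX} J. Huang and R. Xu, {\em Approximation properties and local matrix
structure in noncommutative $L_p$-spaces}, preprint 2026, arXiv:2611.40930.
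\bibitem{I} M. Izumi, {\em $E_0$-semigroups: around and beyond Arveson's work},
Journal of Operator Theory {\bf 68} (2012), 335--363.
\bibitem{JNRX} M. Junge, N. J. Nielsen, Z.-J. Ruan and Q. Xu, {\em
$\mathcal{COL}_p$ spaces---the local structure of non-commutative $L_p$
spaces}, Advances in Mathematics {\bf 187} (2004), 257--319.
\bibitem{JOR} M. Junge, N. Ozawa and Z.-J. Ruan, {\em On $\mathcal{OL}_\infty$
structures of nuclear $C^*$-algebras}, Mathematische Annalen {\bf 325} (2003),
449--483.
\bibitem{L} E. C. Lance, {\em On nuclear $C^*$-algebras}, Journal of Functional
Analysis {\bf 12} (1973), 157--176.
\bibitem{LR} J. Lindenstrauss and H. P. Rosenthal, {\em The $\mathcal{L}_p$
spaces}, Israel Journal of Mathematics {\bf 7} (1969), 325--349.
\bibitem{OR} T. Oikhberg and H. P. Rosenthal, {\em Extension properties for the
space of compact operators}, Journal of Functional Analysis {\bf 179} (2001),
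251--308.
\bibitem{P} V. I. Paulsen, {\em Completely Bounded Maps and Operator Algebras},
Cambridge University Press, 2002.
\bibitem{PS} V. I. Paulsen and C.-Y. Suen, {\em Commutant representations of
completely bounded maps}, Journal of Operator Theory {\bf 13} (1985), 87--101.
\bibitem{Pi} G. Pisier, {\em The operator Hilbert space $OH$, complex
interpolation and tensor norms}, Memoirs of the American Mathematical Society
{\bf 122} (1996), no. 585.
\bibitem{PSh} G. Pisier and D. Shlyakhtenko, {\em Grothendieck's theorem for
operator spaces}, Inventiones Mathematicae {\bf 150} (2002), 185--217.
\bibitem{R} H. P. Rosenthal, {\em The complete separable extension property},
Journal of Operator Theory {\bf 43} (2000), 329--374.
\bibitem{T} M. Takesaki, {\em Theory of Operator Algebras II}, Springer, 2003.
\end{thebibliography}
\end{document}
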